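\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defin}[theorem]{Definition}
\newtheorem*{theorem*}{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\De}{\Delta}
\newcommand{\one}{\mathbf 1}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\sgn}{sgn}

\title{\bf On uniqueness and condensation of the Bethe roots\\ of the XXZ chain up to half-filling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every anisotropy $\De>-1$ and every even length $L$, each admissible set of quantum numbers labels exactly one real solution of the logarithmic Bethe equations of the XXZ spin-$1/2$ chain. The ground state roots condense at the optimal rate $1/L$ in every magnetisation sector, with an absolute constant when $\De\ge0$. We then analyse the counting function at and near half-filling in the whole critical range $-1<\De\le1$. This yields the conformal form of the energies at zero magnetic field, with central charge $1$ and explicit remainders. At $\De=1$ we also prove the leading logarithmic corrections, including the term $3/(8\ln^3L)$ predicted for the ground state.
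\end{abstract}

\section*{Introduction}

The periodic XXZ chain of even length $L$ has the Hamiltonian
\[
H=J\sum_{a=1}^L\big\{\sigma^x_a\sigma^x_{a+1}+\sigma^y_a\sigma^y_{a+1}+\De\,\sigma^z_a\sigma^z_{a+1}\big\},\qquad J>0 .
\]
We assume $\De>-1$. The number $N$ of down spins is conserved. We take $1\le N\le L/2$ and put $S=L/2-N$. The sector $S=0$, called half-filling, contains the ground state of $H$. We use the parametrisation
\[
\begin{array}{lllll}
|\De|<1: & \De=\cos\zeta,\ 0<\zeta<\pi, & s(\la)=\sinh\la, & \gamma=\sin\zeta, & g=1-\zeta/\pi,\\
\De=1: & \zeta=1, & s(\la)=\la, & \gamma=1, & g=1,\\
\De>1: & \De=\cosh\zeta,\ \zeta>0, & s(\la)=\sin\la, & \gamma=\sinh\zeta. &
\end{array}
\]
Let $p$ and $\theta$ be the continuous odd functions on $\R$ with
\[
\e^{-\ii p(\la)}=\frac{s(\ii\zeta/2+\la)}{s(\ii\zeta/2-\la)},\qquad
\e^{-\ii\theta(\la)}=\frac{s(\ii\zeta+\la)}{s(\ii\zeta-\la)},
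\]
and let $K=\theta'/2\pi$. The Ansatz of Bethe and Orbach \cite{Bethe,Orbach} builds eigenvectors of $H$ from solutions $\la_1,\dots,\la_N$ of the logarithmic Bethe equations
\begin{equation}\label{BE}
\xi(\la_a)=I_a\in\mathbb Z+\tfrac{N+1}2,\qquad
\xi(\la)=\frac{L}{2\pi}p(\la)-\frac1{2\pi}\sum_{b=1}^N\theta(\la-\la_b).
\end{equation}
The function $\xi$ is the counting function, and the eigenvalue is
\begin{equation}\label{energy}
E=J\De L-2J\gamma\sum_{a=1}^Np'(\la_a).
\end{equation}

Yang and Yang \cite{YY1} showed that the ground state of the sector $N$ comes from a real solution with $I_a=I_a^0:=a-\frac{N+1}2$. They proved that this solution is unique when $\De\le0$, by a convexity argument which fails for $\De>0$. For the Heisenberg chain, Lin and Roan \cite{LR} obtained uniqueness at small sizes. Kozlowski \cite{Koz} obtained it for large $L$, provided that $N/L$ stays away from $1/2$ when $\De\le1$.

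For large $L$ the ground state roots condense on $[-q,q]$ with a density $\rho(\cdot|q)$ determined by
\begin{equation}\label{lin}
\rho(\la|q)+\int_{-q}^qK(\la-\mu)\rho(\mu|q)\,\dd\mu=\frac{p'(\la)}{2\pi},\qquad \int_{-q}^q\rho(\la|q)\,\dd\la=D:=\frac NL .
\end{equation}
After partial results of Gusev and of Dorlas and Samsonov, this was proved for all $\De>-1$ in \cite{Koz}. That paper also expands $\xi/L$ to all orders in $1/L$, except when $-1<\De\le1$ and $D\to1/2$. There $q$ diverges and only an error $o(1)$ is obtained. Duminil-Copin, Kozlowski, Krachun, Manolescu and Tikhonovskaia \cite{DKKMT}, who use the opposite sign of $\De$, then obtained condensation at the rate $C/(\zeta L)$ for all $N$ when $\De\ne1$. At $\De=1$ their rate is $C\ln L/L$, for $S\ge C\ln^2L$. They leave open whether the roots are analytic in $\De$ for all $N\le L/2$.

The excluded case is that of the critical chain at zero field. Put
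\[
e(D)=J\De-2J\gamma\int_{-q}^qp'(\la)\rho(\la|q)\,\dd\la,\qquad e_\infty=e(\tfrac12),\qquad v_F=\frac{2\pi J\gamma}{\zeta}.
\]
Formal Bethe Ansatz computations \cite{dVW,Hamer,WE,KBP,DdV} and numerics \cite{ABB} predict that $E-Le_\infty$ is of order $1/L$ and is governed by a conformal field theory of central charge $1$. At $\De=1$ logarithms appear \cite{WE}. For the ground state, Affleck, Gepner, Schulz and Ziman \cite{AGSZ} predicted a relative correction $3/(8\ln^3L)$, whose amplitude was checked numerically in \cite{Klu}. Condensation at the rate $1/L$ determines $E$ only up to $O(1)$, and we know of no earlier proof of these predictions for $\De\neq0$. The recent works \cite{DKLM,ADHLM} establish conformal behaviour for a different object, the height function of the six-vertex model, and we do not use them.

We state our results here for the ground state of each sector. Excited states are covered by Theorems \ref{unique}, \ref{count}, \ref{dens}, \ref{conf} and \ref{logs}. Estimates uniform in $S$ are given in Theorem \ref{cross}.

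\begin{theorem*}
Let $\De>-1$, let $L$ be even, $1\le N\le L/2$, and $I_a=I_a^0$.
\begin{itemize}
\item[i)] The system \eqref{BE} has exactly one real solution.
\item[ii)] If $\De\ge0$, then for every absolutely continuous $f$,
\[
\Big|\frac1L\sum_{a=1}^Nf(\la_a)-\int_{-q}^qf(\la)\rho(\la|q)\,\dd\la\Big|\le\frac7{2L}\|f'\|_{L^1}.
\]
\item[iii)] If $-1<\De\le1$, $S$ is fixed and $L\to\infty$, then
\[
E=Le_\infty+\frac{2\pi v_F}L\Big(-\frac1{12}+\frac{gS^2}2+O(\epsilon_L)\Big),\qquad
\epsilon_L=\begin{cases}L^{-2},&-1<\De<\frac12,\\ L^{-2}\ln L,&\De=\frac12,\\ L^{-4\zeta/(\pi-\zeta)},&\frac12<\De<1,\\ 1/\ln L,&\De=1.\end{cases}
\]
\item[iv)] If $\De=1$ and $S=0$, then
\[
E=Le_\infty-\frac{\pi v_F}{6L}\Big(1+\frac3{8\ln^3L}+O\Big(\frac{\ln\ln L}{\ln^4L}\Big)\Big).
\]
\end{itemize}
\end{theorem*}

The exponents in iii) are those of the corrections predicted in \cite{ABB,Luk}.

Uniqueness rests on the following observation. The Hessian determinant of the Yang--Yang action at a real solution is, up to a positive factor, the squared norm of a Bethe vector. All critical points therefore have even index, which leaves room for only one. Hermiticity was used in a related way for the XXX chain in \cite{MTV}. The energies are obtained from an exact identity, a real-line counterpart of the dilogarithm trick of \cite{KBP,DdV}. It requires no monotonicity of $\xi$ near the extreme roots. The number $3/8$ comes from a sum rule based on a partial fraction decomposition used by Pronko and Stroganov \cite{PS}.

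Section \ref{s1} collects facts on the integral equations and proves a maximum principle. Section \ref{s2} treats uniqueness and a priori bounds. Section \ref{s3} studies the counting function near half-filling, and Section \ref{s4} contains the applications.

\section{Some properties of the linear integral equations}\label{s1}

\subsection{The density and the resolvent}

We recall the following facts from \cite{YY2,DGK} and \cite[Section 1]{Koz}. For $0<D\le1/2$, the problem \eqref{lin} has a unique solution, with $q\le\pi/2$ if $\De>1$. The function $\rho(\cdot|q)$ is even and positive on all of $\R$. Put
\[
X(\la)=L\int_0^\la\rho(\mu|q)\,\dd\mu,\qquad n_0=\max\big(-\tfrac N2,\min(X,\tfrac N2)\big),
\]
so that $\dd n_0=L\rho(\la|q)\one_{[-q,q]}\dd\la$.

If $\De>1$, then $K(\la)=\sum_{j\in\mathbb Z}K_0(\la+j\pi)$ with $K_0(\la)=\zeta/\pi(\la^2+\zeta^2)$.

Now let $-1<\De\le1$. Then $p(\infty)=\pi g$ and $\int K=2g-1$. The kernel $K$ is even and has the sign of $\De$, and $|K|$ is non-increasing on $\R_+$. At $D=1/2$ one has $q=\infty$, and the density is $\rho_\infty(\la)=1/(2\zeta\cosh(\pi\la/\zeta))$. We write $X_\infty=L\int_0^\la\rho_\infty$. Integrating \eqref{lin} gives
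\begin{equation}\label{XK}
X+K*n_0=\frac{Lp}{2\pi}=X_\infty+K*X_\infty .
\end{equation}
The resolvent $R$ is defined by $R+K*R=K$. It is even, has the sign of $\De$, and $r:=\int R=1-1/(2g)$.

In Lemma \ref{decay}, in Section \ref{s3} and from Section \ref{s42} on, we use the variable $x=\pi\la/\zeta$. Functions keep their names, and $K,R$ are multiplied by $\zeta/\pi$ so that convolutions are unchanged. In this variable
\[
\sigma(x):=X_\infty'(x)=\frac L{2\pi\cosh x},\qquad \tau(x):=\int_x^\infty\sigma=\frac L\pi\arctan\e^{-x},
\]
and $\sigma\ge\tau/2$ on $\R_+$. With $\nu=(\pi-\zeta)/\zeta$, the Fourier transform of $R$ is
\[
\widehat R(k)=\frac{\sinh((\nu-1)\pi k/2)}{2\sinh(\nu\pi k/2)\cosh(\pi k/2)}\quad(|\De|<1),\qquad
\widehat R(k)=\frac1{1+\e^{\pi|k|}}\quad(\De=1).
\]
For $z\ge0$ define
\[
h(z)=\begin{cases}\e^{-z},&-1<\De<\frac12,\\ (1+z)\e^{-z},&\De=\frac12,\\ \e^{-2z/\nu},&\frac12<\De<1,\\ (1+z)^{-1},&\De=1.\end{cases}
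\]

\begin{lemma}\label{decay}
The function $R$ is smooth. If $|\De|<1$, then $|R^{(j)}(x)|\le C_jh(|x|)$ for all $j\ge0$. If $\De=1$, then $R^{(j)}(x)=\partial_x^j\frac1{4x^2}+O(|x|^{-4-j})$ at infinity.
\end{lemma}

\begin{proof}
For $|\De|<1$, $\widehat R$ decays exponentially in horizontal strips. Its possible poles nearest to $\R$ are $\pm\ii\min(1,2/\nu)$. They are at most simple unless $\nu=2$, that is $\De=1/2$, when they are double. Shifting the contour gives the bound. For $\De=1$, integrate by parts in $R(x)=\frac1\pi\int_0^\infty\frac{\cos kx}{1+\e^{\pi k}}\dd k$ and in its derivatives.
\end{proof}

\subsection{A maximum principle}

Part ii) of the next lemma covers the borderline case $\|k\|_{L^1}=1$, which occurs for $\De\ge1$.

\begin{lemma}\label{max}
Let $k\in L^1(\R)$ be even and $B>0$. Let $w$ be a bounded function which is continuous and non-increasing on each component of $\R\setminus Z$, where $Z\ne\emptyset$ is locally finite. Assume either that $Z$ is finite and $|w(\pm\infty)|\le B$, or that $w$ and $Z$ are periodic. Assume that for all $z\in Z$,
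\begin{equation}\label{maxhyp}
\begin{aligned}
w(z^+)>B\ &\Longrightarrow\ w(z^+)+k*w(z)\le B,\\
w(z^-)<-B\ &\Longrightarrow\ w(z^-)+k*w(z)\ge-B.
\end{aligned}
\end{equation}
\begin{itemize}
\item[i)] If $\|k\|_{L^1}<1$, then $\|w\|_\infty\le B/(1-\|k\|_{L^1})$.
\item[ii)] If $k\ge0$ is non-increasing on $\R_+$ and $\|k\|_{L^1}\le1$, then $\|w\|_\infty\le7B$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $M=\|w\|_\infty>B$. By monotonicity, $M=w(z^+)$ or $M=-w(z^-)$ for some $z\in Z$. The hypotheses are invariant under $w(\la)\mapsto-w(-\la)$, so we may assume $M=w(z^+)$. Then
\begin{equation}\label{max1}
k*w(z)\le B-M,
\end{equation}
and i) follows.

We turn to ii). If $w\ge-B$ on $(-\infty,z)$, then $k*w(z)\ge-(M+B)/2$, so $M\le3B$. Otherwise there is a largest $z'\in Z$ with $z'\le z$ and $w(z'^-)<-B$. Then $w\ge-B$ on $(z',z)$, and $k*w(z')>0$ by \eqref{maxhyp}. Put $\alpha=\int_0^{z-z'}k\le1/2$. We have $k*w(z)\ge-M+(M-B)\alpha$. By \eqref{max1} this gives $(M-B)\alpha\le B$, hence $M\alpha\le3B/2$. Finally,
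\[
M-B\le k*w(z')-k*w(z)\le M\|k(\cdot+z-z')-k\|_{L^1}=4M\int_0^{(z-z')/2}k\le4M\alpha\le6B.\qedhere
\]
\end{proof}

\section{Solvability and boundedness}\label{s2}

\subsection{Positivity of the Gaudin determinant}

Put $\eta=\ii\zeta$, so that $s(\eta)=\ii\gamma$. Define the monodromy matrix
\[
\begin{pmatrix}\mathsf A&\mathsf B\\ \mathsf C&\mathsf D\end{pmatrix}(\la)=\mathsf L_L(\la)\cdots\mathsf L_1(\la),\qquad
\mathsf L_j(\la)=\begin{pmatrix}s(\la+\frac\eta2\sigma_j^z)&s(\eta)\sigma_j^-\\ s(\eta)\sigma_j^+&s(\la-\frac\eta2\sigma_j^z)\end{pmatrix}.
\]
Let $|0\rangle$ be the state with all spins up and $\Psi=\prod_j\mathsf B(\la_j)|0\rangle$. Set
\[
\mathsf a(\mu)=s(\mu+\tfrac\eta2)^L,\quad \mathsf d(\mu)=s(\mu-\tfrac\eta2)^L,\quad Q(\mu)=\prod_js(\mu-\la_j),
\]
\[
\mathfrak t(\mu)=\frac{\mathsf a(\mu)Q(\mu-\eta)+\mathsf d(\mu)Q(\mu+\eta)}{Q(\mu)}.
\]
For real roots, \eqref{BE} implies that the numerator of $\mathfrak t$ vanishes at every $\la_j$.

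We use two known formulae, valid for such a solution when $s(\la_j-\la_k)\ne0$ for $j\neq k$. The first is Slavnov's formula \cite{Sla,KMT}: for generic $\mu_1,\dots,\mu_N$,
\begin{equation}\label{slavnov}
\langle0|\prod_k\mathsf C(\mu_k)\,\Psi=\prod_j\mathsf d(\la_j)\cdot\frac{\det[\partial_{\la_j}\mathfrak t(\mu_k)]}{\det[1/s(\mu_k-\la_j)]}.
\end{equation}
The second is its limit $\mu_k\to\la_k$, the Gaudin--Korepin formula \cite{Kor,KMT}:
\begin{equation}\label{gaudin}
\langle0|\prod_k\mathsf C(\la_k)\,\Psi=\big(2\pi\ii\,s(\eta)\big)^N\prod_j\mathsf d(\la_j)^2\prod_{j\ne k}\frac{s(\la_j-\la_k+\eta)}{s(\la_j-\la_k)}\,\det G,
\end{equation}
where $G_{jk}=\xi'(\la_j)\delta_{jk}+K(\la_j-\la_k)$.

\begin{prop}\label{detpos}
Let $\la_1,\dots,\la_N$ be a real solution of \eqref{BE} with $s(\la_j-\la_k)\ne0$ for $j\ne k$. Then $\Psi\ne0$ and $\det G>0$.
\end{prop}

\begin{proof}
For real $\la$, taking the adjoint of each entry of $\mathsf L_j(\la)$ amounts to conjugating this $2\times2$ matrix by $\sigma^y$. Operators on different sites commute, so the same holds for the monodromy matrix. Hence $\mathsf B(\la)^\dagger=-\mathsf C(\la)$.

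The product of the Bethe equations gives $\prod_j\mathsf d(\la_j)=\prod_j\mathsf a(\la_j)=\prod_j\overline{\mathsf d(\la_j)}$. Thus \eqref{gaudin} becomes
\[
\|\Psi\|^2=(2\pi\gamma)^N\prod_j|\mathsf d(\la_j)|^2\prod_{j<k}\frac{|s(\la_j-\la_k+\eta)|^2}{s(\la_j-\la_k)^2}\,\det G.
\]
The factor in front of $\det G$ is positive, so it is enough to prove $\Psi\ne0$.

Suppose $\Psi=0$. By \eqref{slavnov}, the functions $\partial_{\la_j}\mathfrak t$ are linearly dependent, say $\sum_jc_j\partial_{\la_j}\mathfrak t=0$ with $c\ne0$. At $\mu=\eta/2$ the function $\mathsf d$ vanishes to order $L$, while $\mathsf a(\mu)$, $Q(\mu)$ and $Q(\mu-\eta)$ are non-zero. Moreover,
\[
\partial_{\la_j}\ln\frac{Q(\mu-\eta)}{Q(\mu)}=\frac{-s(\eta)}{s(\mu-\la_j)s(\mu-\la_j-\eta)}.
\]
It follows that
\[
f(z)=\sum_{j=1}^N\frac{c_j}{s(z-\la_j+\frac\eta2)\,s(z-\la_j-\frac\eta2)}
\]
vanishes to order at least $L$ at $z=0$.

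Put $y=\e^{2z}$, $y=z$ or $y=\e^{2\ii z}$ according to whether $|\De|<1$, $\De=1$ or $\De>1$. Up to a factor $y$ in the first and third cases, $f$ is a rational function of $y$ whose numerator has degree at most $2N-2<L$. Hence $f=0$. But the $2N$ poles $\la_j\pm\eta/2$ give distinct values of $y$, so $c=0$, a contradiction.
\end{proof}

\subsection{Existence and uniqueness of real solutions}

\begin{defin}
Quantum numbers $I_1<\dots<I_N$ in $\mathbb Z+\frac{N+1}2$ are \emph{admissible} if
\begin{itemize}
\item $|I_a|<I_*:=\frac{N-1}2+g(S+1)$ for all $a$, when $-1<\De\le1$;
\item they are pairwise distinct modulo $L-N$, when $\De>1$.
\end{itemize}
\end{defin}

The numbers $I_a^0$ are always admissible. For $\De\le1$ the bound $I_*$ is that of \cite{Koz}, and we put no restriction on the number of holes. At $\De=1$ there are $\binom{L-N}N$ admissible sets.

\begin{theorem}\label{unique}
For all $\De>-1$, all even $L$, all $N\le L/2$ and all admissible quantum numbers, \eqref{BE} has exactly one real solution. It satisfies $\la_1<\dots<\la_N$, its Bethe vector is non-zero, and $G$ is positive definite. For $I_a=I_a^0$ one has $\la_{N+1-a}=-\la_a$, and $\la_a/\zeta$ is real analytic in $\De\in(-1,\infty)$.
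\end{theorem}

\begin{proof}
The real solutions are the critical points of the Yang--Yang action
\[
\cY(\boldsymbol\la)=\frac L{2\pi}\sum_a\int_0^{\la_a}p-\frac1{2\pi}\sum_{a<b}\int_0^{\la_a-\la_b}\theta-\sum_aI_a\la_a,
\]
whose Hessian is $G$. As in \cite{Koz}, we first show that $\cY\to+\infty$ at infinity.

If $\De>1$, then $p(\la)-2\la$ and $\theta(\la)-2\la$ are bounded, so $\cY\ge\frac{L-N}{2\pi}|\boldsymbol\la|^2-O(|\boldsymbol\la|)$. If $\De\le1$, then $\cY=\cY_\infty+o(|\boldsymbol\la|)$, where
\[
\cY_\infty(\boldsymbol\la)=\frac{gL}2\sum_a|\la_a|-\big(g-\tfrac12\big)\sum_{a<b}|\la_a-\la_b|-\sum_aI_a\la_a.
\]
Let $A$ be a set of $j\ge1$ indices. Then $|\sum_{a\in A}I_a|<j(I_*-\frac{j-1}2)$. Since $I_*=\frac{gL}2-(g-\frac12)(N-1)$, this gives $\cY_\infty(\pm\one_A)>gj(j-1)\ge0$. Therefore
\[
\cY_\infty(\boldsymbol\la)=\int_0^\infty\Big[\cY_\infty\big(\one_{\{a:\la_a>y\}}\big)+\cY_\infty\big(-\one_{\{a:\la_a<-y\}}\big)\Big]\dd y\ge c\max_a|\la_a|
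\]
for some $c>0$, as required.

At a critical point the $\la_a$ are distinct, because the $I_a$ are. If $\De>1$ they are distinct modulo $\pi$, because $\xi(\la+\pi)=\xi(\la)+L-N$. By Proposition \ref{detpos}, every critical point is non-degenerate and has even index.

The sublevel sets of $\cY$ are compact. By \cite[Theorem 3.5]{Milnor}, $\R^N$ has the homotopy type of a CW complex with one cell for each critical point, of dimension equal to its index. All cells have even dimension, so all cellular boundary maps vanish. The number of cells thus equals the total rank of the homology of $\R^N$, which is $1$.

The unique critical point is the global minimum, so $G$ is positive definite. Exchanging $\la_a$ and $\la_b$ changes $\cY$ by $(I_a-I_b)(\la_a-\la_b)$, which must be non-negative. This gives the ordering.

For $I_a=I_a^0$, symmetry follows from uniqueness. Analyticity follows from uniqueness and the implicit function theorem. This includes $\De=1$: near that point $p(\zeta y)$ and $\theta(\zeta y)$ are jointly analytic in $(y,\De)$. For instance, $2\arctan(\tanh(\zeta y)/\tan\zeta)$ is analytic in $(y,\zeta^2)$, and $\De>1$ corresponds to $\zeta^2<0$.
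\end{proof}

\subsection{Distance between the roots and the quantiles}

For an admissible solution put
\[
n(\la)=\frac12\sum_a\sgn(\la-\la_a),\qquad d_a=I_a-I_a^0,\qquad m=\#\{a:|I_a|>\tfrac{N-1}2\}.
\]
Thus $m$ is the number of particle-hole pairs. The $d_a$ form a non-decreasing sequence of integers, and
\begin{equation}\label{atroots}
(n-\xi)(\la_a^\pm)=\pm\tfrac12-d_a.
\end{equation}
If $\De\le1$, admissibility implies $|d_a|\le S$. In that case also
\begin{equation}\label{xiK}
\xi+K*n=Lp/2\pi.
\end{equation}
Let $c_\De=7$ for $\De\ge0$ and $c_\De=1/(2g)$ for $\De<0$. The comparison of roots with quantiles also underlies \cite{DKKMT}, where it is obtained from a fixed point theorem.

\begin{prop}\label{discrep}
For $-1<\De\le1$ and all admissible quantum numbers,
\[
\|n-n_0\|_\infty\le c_\De(m+\tfrac12),\qquad \|n-X_\infty\|_\infty\le c_\De(S+\tfrac12).
\]
For $\De>1$ and $I_a=I_a^0$, the roots lie in $(-\frac\pi2,\frac\pi2)$ and $\|n-n_0\|_\infty\le7/2$.
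\end{prop}

\begin{proof}
Let $\De\le1$. We apply Lemma \ref{max} with $k=K$ and $Z=\{\la_a\}$, using part ii) if $\De\ge0$ and part i) if $\De<0$.

For $V=n-X_\infty$, equations \eqref{XK} and \eqref{xiK} give $V+K*V=n-\xi$. Also $V(\pm\infty)=\mp S/2$. By \eqref{atroots}, the hypotheses hold with $B=S+\frac12$.

For $w=n-n_0$ we have $w(\pm\infty)=0$ and $\xi=X-K*w$. Hence
\[
w(\la_a^+)+K*w(\la_a)=\tfrac12-d_a+(X-n_0)(\la_a).
\]
Suppose that $w(\la_a^+)>m+\frac12$. Then $n_0(\la_a)<N/2$, so $(X-n_0)(\la_a)\le0$. Moreover $a\ge w(\la_a^+)>m$, so $d_a\ge d_{m+1}\ge-m$. This is the first condition in \eqref{maxhyp} with $B=m+\frac12$. The second is symmetric.

Now let $\De>1$. By symmetry, $\xi(\pm\frac\pi2)=\pm\frac{L-N}2$, which is none of the $I_a^0$. So no root crosses $\pm\pi/2$ as $\De$ varies. Since $\la_a=O(\zeta)$ as $\De\downarrow1$, all roots lie in $(-\frac\pi2,\frac\pi2)$. Thus $w(\pm\frac\pi2)=0$, and we extend $w$ from this interval by $\pi$-periodicity. An integration by parts gives $\xi=X-K_0*w$. The previous argument then applies with $k=K_0$ and $m=0$.
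\end{proof}

\section{The counting function near half-filling}\label{s3}

In this section $-1<\De\le1$, the variable is $x=\pi\la/\zeta$, and the roots are $x_a$. Constants depend only on $\De$ unless stated otherwise. Put $V=n-X_\infty$ and $u=n-\xi$. We have seen that $u=V+K*V$. Hence, for every admissible solution,
\begin{equation}\label{NLIE}
\xi=X_\infty-R*u,\qquad V=u-R*u,\qquad u(\pm\infty)=\mp gS,\qquad \|u\|_\infty\le C(S+1).
\end{equation}
The first equation is the one introduced by de Vega and Woynarovich \cite{dVW}. The bound comes from Proposition \ref{discrep}.

\subsection{Leading asymptotics}

We fix a small $\varepsilon_0>0$, depending on $\De$, in the course of the proofs.

\begin{defin}
An admissible solution is an \emph{$(\ell,B)$-state} if $B$ is an integer with $S+1\le B\le\varepsilon_0L$ and $d_a=\ell$ for $B<a\le N-B$. We then write
\[
U=u+\ell,\qquad \La=\ln(L/B),\qquad \omega(x)=\min\big(1,\e^{3(|x|-\La)}\big).
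\]
\end{defin}

The ground state of a sector with $S+1\le\varepsilon_0L$ is a $(0,S+1)$-state.

Let $|f|_3=\sum_{j\le3}|f^{(j)}|$. For a weight $\omega'\ge0$ we write $W\prec\omega'$ if
\[
\Big|\int fW\Big|\le C\int|f|_3\,\omega'\qquad\text{for all }f\in C^3(\R)\text{ for which the right side is finite}.
\]
A pointwise bound $|W|\le C\omega'$ implies $W\prec\omega'$. If $W_1\prec\omega_1$ and $W_2\prec\omega_2$, then applying the definition in each variable gives
\begin{equation}\label{twice}
\Big|\iint\phi(x,y)W_1(x)W_2(y)\Big|\le C\iint|\phi|_{3,3}\,\omega_1(x)\omega_2(y),\qquad|\phi|_{3,3}=\sum_{j,k\le3}|\partial_x^j\partial_y^k\phi|.
\end{equation}

\begin{lemma}\label{osc}
Let $\cJ$ be an interval with endpoints $\pm\La+O(1)$ on which $\xi'\ge c\sigma$ and $|\xi^{(j)}|\le C\sigma$ for $1\le j\le4$. Let $\chi$ be a smooth cutoff with values in $[0,1]$ and uniformly bounded derivatives, supported in $\cJ$ and equal to $1$ at distance at least $1$ from $\R\setminus\cJ$. If $b$ is $1$-periodic with mean zero and $|b|\le1$, then $\chi\,b(\xi)\prec B^{-3}\omega\one_\cJ$.
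\end{lemma}

\begin{proof}
Let $b_1$ be the periodic primitive of $b$ with mean zero. For $F$ supported in $\cJ$ we have $\int Fb(\xi)=-\int(F/\xi')'\,b_1(\xi)$. Three such steps, starting from $F=f\chi$, give the bound $C\int_\cJ|f|_3\sigma^{-3}$. On $\cJ$ we have $\sigma^{-3}\le CB^{-3}\omega$.
\end{proof}

\begin{theorem}\label{count}
For every $(\ell,B)$-state,
\begin{equation}\label{weak}
U\prec B\omega,\qquad U^2-\tfrac1{12}\prec B^2\omega,
\end{equation}
and
\begin{equation}\label{xiest}
|\xi(x)-X_\infty(x)-r\ell|\le CB\,h(\La-|x|)\qquad\text{for }|x|\le\La.
\end{equation}
Every root with $d_a\ne\ell$ satisfies $\sgn(d_a-\ell)\,x_a\ge\La-C$.
\end{theorem}

\begin{proof}
By \eqref{NLIE} and Lemma \ref{decay}, $|\xi^{(j+1)}-\sigma^{(j)}|\le C_1B$ for $0\le j\le3$. Let $A=C_0B$ with $C_0$ a large integer, and take $\varepsilon_0$ small compared with $1/C_0$. Put $\cJ=[x_A,x_{N+1-A}]$.

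Since $|V|\le CB$, both $\tau(x_{N+1-A})$ and $\tau(-x_A)$ equal $A+O(B)$, with an error independent of $C_0$. They therefore lie in $[A/2,2A]$. It follows that $\cJ$ has endpoints $\pm\La+O(1)$ and that $\sigma\ge A/4\ge2C_1B$ on $\cJ$. So Lemma \ref{osc} applies on $\cJ$. Since $(d_a)$ is non-decreasing, the claim on the roots with $d_a\neq\ell$ follows too.

On $\cJ$ the function $\xi$ is increasing and the quantum numbers $I_a=I_a^0+\ell$ are consecutive. Hence
\[
U=b(\xi)\quad\text{on }\cJ,\qquad b(y)=\tfrac12-\{y-I_1\},
\]
where $\{\cdot\}$ is the fractional part. Both $b$ and $b^2-\frac1{12}$ have mean zero, so
\begin{equation}\label{inner}
\chi U\prec\omega\one_\cJ,\qquad\chi\,(U^2-\tfrac1{12})\prec\omega\one_\cJ.
\end{equation}
On the support of $1-\chi$ we have $\omega\ge c$ and $|U|\le CB$. This proves \eqref{weak}.

Finally, $\xi-X_\infty-r\ell=-R*U$. By Lemma \ref{decay}, $\int|R|_3(x-y)\,\omega(y)\,\dd y\le Ch(\La-|x|)$ for $|x|\le\La$. This gives \eqref{xiest}.
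\end{proof}

\subsection{The isotropic point}

Here $\De=1$, so that $K(x)=1/(\pi^2+x^2)$, $R>0$ and $r=1/2$. We keep $B$ fixed and allow constants to depend on it. Put $\varpi(x)=(1+||x|-\La|)^{-1}$ and $t(x)=\tanh x$.

\begin{lemma}\label{tails}
For an $(\ell,B)$-state, all roots satisfy $|x_a|\le\La+C$, and
\begin{equation}\label{tail1}
U-(\ell-S)\one_{x>\La}-(\ell+S)\one_{x<-\La}\prec\min(\omega,\varpi).
\end{equation}
For the ground state with $S=0$,
\begin{equation}\label{tail2}
u\prec\min(\omega,\varpi^2),\qquad V\prec\min(\varpi^2,\e^{\La-|x|}).
\end{equation}
\end{lemma}

\begin{proof}
The function $W=V+S/2$ is bounded and equals $\tau(x)-\#\{a:x_a>x\}$. So $W\le C\min(1,\e^{\La-x})$. Since $u+S=W+K*W$, we get $u(x)+S\le C\varpi(x)$ for $x\ge\La$. On the other hand $u(x_N^+)+S=\frac12-d_N+S\ge\frac12$. Thus $x_N\le\La+C$.

Beyond $x_N$ we have $W=\tau$. Hence $|W|\le C\min(1,\e^{\La-x})$ everywhere, and $|u+S|\le C\varpi$ for $x\ge\La$. The left side is symmetric. Together with \eqref{inner}, this gives \eqref{tail1}.

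Now let $S=0$. The weight $\varpi^2$ is comparable to $K(\cdot-\La)+K(\cdot+\La)$, so $K*\varpi^2\le C\varpi^2$. Also $|R|_3\le CK$. By \eqref{inner}, $|R*(\chi u)|\le C\varpi^2$.

Put $Y=(1-\chi)|u|$. For $|x|\le\La+C$ we have $Y\le C\varpi^2$, since $Y$ is bounded and vanishes for $|x|\le\La-C$. Beyond the extreme roots, $u=V+R*u$ with $|V(x)|=\tau(|x|)$. Therefore
\[
Y\le C\varpi^2+R*Y\qquad\text{on }\R.
\]
We iterate this inequality, using $\int R=1/2$ and $\sum_{j\ge1}R^{*j}=K$. The result is $Y\le C(\varpi^2+K*\varpi^2)\le C\varpi^2$, which gives the bound on $u$.

It also gives $|R*u|\le C\varpi^2$. So $V-\chi u=(1-\chi)u-R*u$ is $O(\varpi^2)$. Beyond the extreme roots it is $O(\e^{\La-|x|})$. This gives the bound on $V$.
\end{proof}

We shall use the elementary estimates
\begin{equation}\label{elem}
\int\min\Big(1,\frac1{\La\varpi}\Big)\varpi^2\,\dd x\le C\frac{\ln\La}\La,\qquad\int_{|x|\le\La/2}\omega\,\dd x\le C\e^{-3\La/2}.
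\end{equation}

\begin{prop}\label{sumrule}
For the ground state with $\De=1$ and $S=0$, where $\La=\ln L$, one has
\[
M:=\frac12\int t\,u\,\dd x=\frac12+O\Big(\frac{\ln\La}\La\Big).
\]
Moreover, uniformly for $x$ in compact sets,
\[
\xi(x)=X_\infty(x)-\frac x{2\ln^3L}+O\Big(\frac{\ln\ln L}{\ln^4L}\Big).
\]
\end{prop}

In particular, the expansion of \cite{Koz} in powers of $1/L$ does not extend to this case.

\begin{proof}
\emph{A sum rule.} Consider the rational function
\[
F(\la)=\frac{\la^L}{Q(\la+\ii/2)\,Q(\la-\ii/2)}.
\]
It tends to $1$ at infinity, because $L=2N$. Its residues at $\la_a\pm\ii/2$ are
\[
\frac{(\la_a\pm\ii/2)^L}{Q'(\la_a)Q(\la_a\pm\ii)},
\]
and these are opposite by the Bethe equations. Hence $1-F=\sum_ac_a/((\la-\la_a)^2+\frac14)$ for some constants $c_a$.

Since $\sum\la_a=0$, the expansion at infinity gives $\sum c_a=L/8-\sum\la_a^2$. Since $\int\la^2\rho_\infty=1/8$, this equals $-\int\la^2\dd V=2\int\la V\dd\la$. Also $\int(1-F)\dd\la=2\pi\sum c_a$. In the variable $x=\pi\la$ we obtain
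\begin{equation}\label{SR}
\int(1-F)\,\dd x=4\int xV\,\dd x.
\end{equation}

\emph{The left side.} A Fourier transform gives
\[
\int\rho_\infty(\mu)\ln\big((\la-\mu)^2+\tfrac14\big)\dd\mu=\ln|\la|-\ln\tanh\frac{\pi|\la|}2.
\]
Writing $\dd n=L\rho_\infty\dd\la+\dd V$ in $\ln F$ and integrating by parts, we find
\[
F=\tanh^L(|x|/2)\,\e^{-k*V(x)},\qquad k(x)=\frac{2x}{x^2+\pi^2/4}.
\]
As $|k|_3\le C/(1+|x|)$, \eqref{tail2} gives $|k*V|\le C\varpi$.

For $|x|\ge3\La$ we use that $V$ is odd and write $k*V(x)=\int[k(x-y)-k(x)]V(y)\dd y$. For $|y|\le|x|/2$, the bracket and its derivatives in $y$ are $O((1+|y|)/x^2)$. The remaining $y$ contribute $O(\e^{\La-|x|/2})$. So $|k*V(x)|\le C\La/x^2$ for $|x|\geq3\La$.

Altogether $\int_{|x|>\La}|k*V|\le C\ln\La$. Since $\int|\tanh^L(|x|/2)-\one_{|x|>\La}|\,\dd x\le C$, the left side of \eqref{SR} equals $2\La+O(\ln\La)$.

\emph{The right side.} We have $|x-\La t|_3\le C/\varpi$. By \eqref{tail2}, $\int xV=\La\int tV+O(\ln\La)$. Next, $\int tV=\int(t-R*t)u$, and $|t/2-R*t|_3\le C/(1+|x|)$. Hence $\int tV=M+O(1/\La)$. Now \eqref{SR} reads $2\La=4\La M+O(\ln\La)$, which is the first claim.

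\emph{The counting function.} Since $u$ is odd, $R*u(x)=\int f_xu$ with $f_x(y)=\frac12[R(y-x)-R(y+x)]$. By Lemma \ref{decay}, for bounded $x$ and $|y|\ge\La/2$,
\[
\Big|f_x-\frac{x\,t}{2\La^3}\Big|_3(y)\le\frac C{\La^3}\min\Big(1,\frac1{\La\varpi(y)}\Big).
\]
By \eqref{tail2} and \eqref{elem}, $R*u(x)=xM/\La^3+O(\ln\La/\La^4)$. The second claim follows from \eqref{NLIE}.
\end{proof}

\section{Applications}\label{s4}

\subsection{Condensation at the optimal rate}

\begin{theorem}\label{dens}
Consider an admissible solution with $m$ particle-hole pairs, and assume $m=0$ if $\De>1$. For every absolutely continuous $f$,
\[
\Big|\frac1L\sum_{a=1}^Nf(\la_a)-\int_{-q}^qf(\la)\rho(\la|q)\,\dd\la\Big|\le\frac{c_\De(m+\frac12)}L\|f'\|_{L^1}.
\]
\end{theorem}

\begin{proof}
The left side is $L^{-1}|\int f'(n-n_0)|$. Apply Proposition \ref{discrep}.
\end{proof}

Since $n-n_0$ has jumps of size $1$, no constant below $1/2$ can replace $c_\De(m+\frac12)$. For the ground state with $\De<0$, the bound adds nothing to \cite{DKKMT}.

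\subsection{The conformal structure at zero field}\label{s42}

From now on $-1<\De\le1$, and we use the notation of Section \ref{s3}, with $t=\tanh$. Put
\[
\Phi(x,y)=\big(t(x)-t(y)\big)R'(x-y),\qquad\langle W_1,W_2\rangle=\iint\Phi(x,y)W_1(x)W_2(y)\,\dd x\,\dd y.
\]
The kernel $\Phi$ is symmetric. Let $h_1=h$ if $\De<1$ and $h_1=h^3$ if $\De=1$. By Lemma \ref{decay},
\begin{equation}\label{Phi}
|\Phi|_{3,3}\le Ch_1(|x-y|)\times\begin{cases}\e^{-2\min(|x|,|y|)},&xy>0,\\ 1,&xy\le0.\end{cases}
\end{equation}
In particular $\Phi\in L^1(\R^2)$. Moreover,
\begin{equation}\label{Phiw}
\iint|\Phi|_{3,3}\,\omega(x)\omega(y)\le Ch(2\La).
\end{equation}
Indeed, the region $xy>0$ contributes at most $C\int\e^{-2|y|}\omega\le C\e^{-2\La}\le Ch(2\La)$. The region $xy\le0$ contributes at most $C\iint_{\R_+^2}h_1(x+y)\omega(x)\omega(y)\le Ch(2\La)$.

\begin{prop}\label{virial}
For every admissible solution and every $\ell\in\R$, with $U=u+\ell$,
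\begin{equation}\label{vir}
\frac{L(E-Le_\infty)}{2\pi v_F}=\frac{gS^2}2+\frac{\ell^2}{2g}+\sum_a(d_a-\ell)\,t(x_a)-\frac12\int t'U^2-\frac12\langle U,U\rangle.
\end{equation}
\end{prop}

\begin{proof}
In the variable $\la$ we have $p'/2\pi=\rho_\infty+K*\rho_\infty$ and $n+K*n=u+Lp/2\pi$. So
\[
\frac1{2\pi}\sum_ap'(\la_a)=\int\rho_\infty\,\dd(n+K*n)=\frac L{2\pi}\int\rho_\infty p'\,\dd\la+\int\rho_\infty\,\dd u.
\]
By \eqref{energy}, $E-Le_\infty=-v_F\int\dd U/\cosh x$. We integrate by parts and use $\sigma=\xi'+R'*U$, which follows from \eqref{NLIE}:
\begin{equation}\label{v0}
\frac{L(E-Le_\infty)}{2\pi v_F}=-\int t\sigma U=-\int tU\xi'-\int tU\,(R'*U).
\end{equation}
Both integrals on the right converge absolutely, since $\xi'$ and $\sigma$ are integrable. Write $U_\pm=U(\pm\infty)=\ell\mp gS$.

Between the roots, $(U^2/2)'=-U\xi'$. By \eqref{atroots}, $U^2/2$ jumps by $-(d_a-\ell)$ at $x_a$. Hence
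\begin{equation}\label{v1}
-\int tU\xi'=\frac{U_+^2+U_-^2}2-\frac12\int t'U^2+\sum_a(d_a-\ell)\,t(x_a).
\end{equation}

The last integral in \eqref{v0} is the limit as $T\to\infty$ of
\[
\int_{-T}^T\dd x\int_\R\dd y\;t(x)U(x)R'(x-y)U(y).
\]
Since $R'$ is odd, the part $|y|\le T$ equals $\frac12\iint_{[-T,T]^2}\Phi\,U(x)U(y)$, which tends to $\frac12\langle U,U\rangle$. In the part $y>T$, put $x=T-z$ and $y=T+z'$. As $zR'(z)$ is integrable, dominated convergence gives the limit
\[
U_+^2\iint_{\R_+^2}R'(-z-z')\,\dd z\,\dd z'=\frac r2U_+^2.
\]
Likewise the part $y<-T$ tends to $rU_-^2/2$. Thus
\[
\int tU\,(R'*U)=\frac r2(U_+^2+U_-^2)+\frac12\langle U,U\rangle.
\]
Insert this and \eqref{v1} in \eqref{v0}, and use $1-r=1/(2g)$.
\end{proof}

\begin{theorem}\label{conf}
Let $-1<\De\le1$. The following estimates hold with constants depending only on $\De$.
\begin{itemize}
\item[i)] For every admissible solution,
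\[
E=Le_\infty+v_F\sum_{a=1}^N\Big[\cos\frac{2\pi I_a^0}L-\cos\frac{2\pi I_a}L\Big]+O\Big(\frac{(S+1)^2}L\Big).
\]
\item[ii)] For every $(\ell,B)$-state,
\[
E=Le_\infty+\frac{2\pi v_F}L\Big\{-\frac1{12}+\frac{gS^2}2+\frac{\ell^2}{2g}+\sum_a|d_a-\ell|+O\Big(B^2h\big(2\ln\tfrac LB\big)\Big)\Big\}.
\]
\end{itemize}
\end{theorem}

Part i) is the dispersion relation of des Cloizeaux and Pearson \cite{dCP}: a hole with quantum number $I$ costs $v_F\cos(2\pi I/L)$. In part ii), $-1/12$ is the contribution of the central charge $1$. The next two terms form the Gaussian scaling dimension, and the integer $\sum|d_a-\ell|$ is the level of the descendant.

\begin{proof}
For i), take $\ell=0$ in \eqref{vir}. By \eqref{NLIE} and $\Phi\in L^1$, every term except $\sum d_at(x_a)$ is $O((S+1)^2)$. We have $t=\sin(2\pi X_\infty/L)$ and $X_\infty(x_a)=I_a+O(S+1)$. Since $|d_a|\le S$,
\[
\frac{2\pi}Ld_a\,t(x_a)=\cos\frac{2\pi I_a^0}L-\cos\frac{2\pi I_a}L+O\Big(\frac{(S+1)^2}{L^2}\Big).
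\]
It remains to sum over $a$.

For ii), at most $2B$ of the numbers $d_a-\ell$ are non-zero, and each is $O(B)$. By Theorem \ref{count},
\[
\sum_a(d_a-\ell)t(x_a)=\sum_a|d_a-\ell|+O(B^2\e^{-2\La}),\qquad\frac12\int t'U^2=\frac1{12}+O(B^2\e^{-2\La}).
\]
Therefore
\begin{equation}\label{main}
\frac{L(E-Le_\infty)}{2\pi v_F}=-\frac1{12}+\frac{gS^2}2+\frac{\ell^2}{2g}+\sum_a|d_a-\ell|-\frac12\langle U,U\rangle+O(B^2\e^{-2\La}).
\end{equation}
Finally, $\langle U,U\rangle=O(B^2h(2\La))$ by \eqref{weak}, \eqref{twice} and \eqref{Phiw}.
\end{proof}

\subsection{Uniformity in the magnetisation}

The expansions of \cite{Koz} require $N/L$ to stay away from $1/2$. The next result allows $N/L\to1/2$ at any speed. Unlike that of Theorem \ref{conf}, its remainder carries no factor $B^2$.

\begin{theorem}\label{cross}
Let $-1<\De\le1$. Uniformly in $S+1\le\varepsilon_0L$, the ground state energy of the sector $N=L/2-S$ satisfies
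\[
E=L\,e(N/L)-\frac{\pi v_F}{6L}\Big\{1+O\Big(h\big(2\ln\tfrac L{S+1}\big)\Big)\Big\}.
\]
\end{theorem}

\begin{proof}
The case $S=0$ is in Theorem \ref{conf}. Let $S\ge1$ and $B=S+1$, and express $q$ in the variable $x$.

The function $u_0=n_0-X$ is monotone, vanishes on $[-q,q]$, and has limits $\mp gS$ at $\pm\infty$. By \eqref{XK}, $X=X_\infty-R*u_0$. Also $(u_0^2/2)'=-u_0X'$, with no jumps. So the proof of Proposition \ref{virial} applies to $(n_0,X,u_0)$, with $Le(N/L)$ in place of $E$ and no sum over roots. Subtracting the two identities and writing $\delta=u-u_0$, we get
\begin{equation}\label{diff}
\frac{L\big(E-Le(N/L)\big)}{2\pi v_F}=-\frac12\int t'\delta^2-\int t'u_0\delta-\langle u_0,\delta\rangle-\frac12\langle\delta,\delta\rangle.
\end{equation}

\emph{The continuum density.} We claim that
\begin{equation}\label{Xlow}
q=\La+O(1),\qquad X'\ge c\sigma\ge c'B\quad\text{on }[-q-1,q+1].
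\end{equation}
We have $|X^{(j)}-X_\infty^{(j)}|\le CS$ for $0\le j\le4$. In particular $\tau(q)\le CS$. Moreover $X'=\sigma+R*(X'\one_{|x|>q})$.

If $\De\ge0$, this gives $X'\ge\sigma$. Integrating over $[-q,q]$ gives $\tau(q)\ge S/2$, and \eqref{Xlow} follows.

If $\De<0$, it gives $X'\le\sigma$. So $\tau(q)\ge\int_q^\infty X'=gS$, and $q=\La+O(1)$. Here $X'=Lp'/2\pi+|K|*n_0'$, and both $p'$ and $|K|$ are comparable to $\e^{-\beta|x|}$ with $\beta=2\zeta/\pi$. Hence $X'(x)\ge c\,\e^{-\beta|x-q|}X'(q)$ for all $x$, and the two sides are comparable for $x\ge q$. Integrating over $x\ge q$ shows that $X'(q)\ge cS$. This proves \eqref{Xlow} at bounded distance from $\pm q$. Further inside, it follows from $X'\ge\sigma-CS$.

A consequence of \eqref{Xlow} is $|u_0|\le CB\omega$. If $S$ is bounded, then $\int t'u_0^2$ and $\langle u_0,u_0\rangle$ are $O(h(2\La))$. The theorem then follows from the identity for $u_0$ and Theorem \ref{conf}. We may thus assume that $S$ exceeds a large constant.

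\emph{The difference $\delta$.} Let $w=n-n_0$, which is bounded by Proposition \ref{discrep}. Put $\varphi=X-\xi=K*w$. Then $\delta=w+\varphi$ is bounded and $\varphi=R*\delta$. Since $\varphi$ and its derivatives are $O(1)$, the hypotheses of Lemma \ref{osc} on $\xi$ hold on $[-q-1,q+1]$. Also $X(x_N)=N/2+O(1)$, so $|x_N-q|\le C/B$ by \eqref{Xlow}.

Let $q'=\min(q,x_N)$ and $q''=\max(q,x_N)$. On $[-q',q']$ we have $\delta=b(\xi)$, and for $|x|>q''$ we have $w=0$. We claim that $\delta_1=\delta\one_{|x|\le q''}$ satisfies $\delta_1\prec\omega/B$. To see this, apply Lemma \ref{osc} with $\cJ=[-q',q']$. On the two end intervals of $\cJ$ where $\chi\ne1$, one integration by parts gains a factor $1/\xi'=O(1/B)$. The remaining set $q'<|x|\le q''$ has length $O(1/B)$. On both sets, $\sup|f|$ is bounded by the integral of $|f|+|f'|$ over an interval of length $1$ on which $\omega\ge c$. The claim follows.

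Now $\delta=\delta_1+\varphi\one_{|x|>q''}$ and $w=\delta_1-\varphi\one_{|x|\le q''}$. Using both $\varphi=R*\delta$ and $\varphi=K*w$, we obtain
\[
\|\varphi\|_\infty\le\frac CB+\min\big(\|R\|_{L^1},\|K\|_{L^1}\big)\|\varphi\|_\infty.
\]
The minimum is less than $1$, because $\|R\|_{L^1}\le1/2$ for $\De\ge0$ and $\|K\|_{L^1}=1-2g$ for $\De<0$. Thus $\varphi=O(1/B)$ and $\delta\prec\omega/B$.

\emph{Conclusion.} By \eqref{twice} and \eqref{Phiw}, the last two terms of \eqref{diff} are $O(h(2\La))$. The product $u_0\delta$ vanishes on $[-q,q]$. It is bounded elsewhere, since $u_0=O(1)$ for $|x|\le q''$ and $\delta=O(1/B)$ for $|x|>q''$. So $\int t'u_0\delta=O(\e^{-2\La})$. Finally, $\delta^2-\frac1{12}\prec\omega$ by Lemma \ref{osc}, so $\frac12\int t'\delta^2=\frac1{12}+O(\e^{-2\La})$.
\end{proof}

\subsection{Logarithmic corrections in the Heisenberg chain}

\begin{theorem}\label{logs}
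Let $\De=1$, so that $v_F=2\pi J$. For $(\ell,B)$-states with $B$ fixed,
\[
E=Le_\infty+\frac{2\pi v_F}L\Big\{-\frac1{12}+\frac{S^2+\ell^2}2+\sum_a|d_a-\ell|-\frac{S^2-\ell^2}{4\ln L}+O\Big(\frac{\ln\ln L}{\ln^2L}\Big)\Big\}.
\]
For the ground state with $S=0$,
\[
E=Le_\infty-\frac{\pi v_F}{6L}\Big\{1+\frac3{8\ln^3L}+O\Big(\frac{\ln\ln L}{\ln^4L}\Big)\Big\}.
\]
\end{theorem}

\begin{proof}
By \eqref{main}, it suffices to evaluate $\langle U,U\rangle$. Write $U=U_1+W$ with $U_1=U_+\one_{x>\La}+U_-\one_{x<-\La}$ and $U_\pm=\ell\mp S$. By \eqref{Phi} and Lemma \ref{decay},
\begin{align*}
\langle U_1,U_1\rangle&=4U_+U_-\int_\La^\infty\!\dd x\int_{-\infty}^{-\La}\!\dd y\,R'(x-y)+O(\e^{-2\La})\\
&=-4U_+U_-\int_{2\La}^\infty R+O(\e^{-2\La})=\frac{S^2-\ell^2}{2\La}+O(\La^{-3}).
\end{align*}
By \eqref{tail1}, \eqref{twice} and \eqref{Phi}, the terms containing $W$ are bounded by
\[
C\e^{-2\La}+C\int_0^\infty\frac{\min(\omega,\varpi)}{(x+\La)^2}\,\dd x\le C\frac{\ln\La}{\La^2}.
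\]
Since $\La=\ln L+O(1)$, the first formula follows.

For the ground state we compare $\Phi$ with $\Phi_0(x,y)=R'(2\La)(1-t(x)t(y))$. The function $|\Phi-\Phi_0|_{3,3}$ is bounded on $\R^2$. When $|x|,|y|\ge\La/2$, it is $O(\e^{-\La})$ if $xy>0$. If $xy<0$, Lemma \ref{decay} bounds it by
\[
\frac C{\La^3}\Big[\min\Big(1,\frac1{\La\varpi(x)}\Big)+\min\Big(1,\frac1{\La\varpi(y)}\Big)\Big].
\]
By \eqref{tail2}, \eqref{twice} and \eqref{elem}, replacing $\Phi$ by $\Phi_0$ in $\langle u,u\rangle$ costs $O(\ln\La/\La^4)$. Since $\int u=0$ and $R'(2\La)=-1/(16\La^3)+O(\La^{-5})$, Proposition \ref{sumrule} gives
\[
\langle u,u\rangle=-4M^2R'(2\La)+O\Big(\frac{\ln\La}{\La^4}\Big)=\frac1{16\La^3}+O\Big(\frac{\ln\La}{\La^4}\Big).
\]
It remains to note that $-\frac1{12}-\frac1{32\La^3}=-\frac1{12}\big(1+\frac3{8\La^3}\big)$.
\end{proof}

\section*{Conclusion}

We have proved uniqueness of the admissible real solutions of the Bethe equations at every size, and we have extended the finite-size analysis to half-filling in the whole critical range.

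Two limitations remain. First, at half-filling we do not obtain an expansion to all orders. In particular, for $|\De|<1$ we bound the correction that follows the conformal term but do not compute its amplitude, which is predicted in \cite{Luk}. Second, only real solutions are treated. The states we describe include the lowest state of every sector but not all low-lying excitations, since some of these involve complex roots.

\end{document}
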